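\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\HH}{\mathrm H}
\newcommand{\tr}{\operatorname{tr}}

\title[Modular resonance and integral monodromy]{Modular resonance and integral monodromy of complex hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32S22, 32S55; Secondary 14N20, 52C35}
\keywords{Aomoto--Betti numbers, Milnor fibre, monodromy, line arrangements, Bogomolov inequality}

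\begin{document}
\begin{abstract}
The Aomoto--Betti numbers $\beta_p$ of a hyperplane arrangement are
combinatorial invariants that bound the prime-power monodromy of its
Milnor fibre $F$. Let $\cA$ be a complex central arrangement of rank at
least three. We prove that $\beta_p(\cA)=0$ for every prime $p\ge7$,
with no hypothesis on the multiplicities. We also prove that a fixed
polynomial of degree eleven annihilates the monodromy on $\HH_1(F;\ZZ)$,
torsion included, and that the order of this monodromy divides a constant
independent of $\cA$. The proofs apply a Bogomolov-type inequality for
weighted lines, with weights read off from a hypothetical cocycle,
together with the Hodge index theorem on finite covers. For $p=5$ we prove
vanishing when no flat of codimension two lies on exactly five
hyperplanes; the general case of this one prime remains open.
\end{abstract}
\maketitle
\tableofcontents

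\section{Introduction}

Let $\cA$ be a central arrangement of $n$ hyperplanes in a complex vector
space, with complement $M$ and reduced equation $Q$. The group
$\HH^1(M;\FF_p)$ has a basis $(e_H)_{H\in\cA}$ dual to the meridians.
Multiplication by $\sigma=\sum e_H$ makes the cohomology ring a complex,
and the \emph{Aomoto--Betti number} is
\[
 \beta_p(\cA)=\dim_{\FF_p}\HH^1\bigl(\HH^\bullet(M;\FF_p),\sigma\bigr).
\]
It depends only on the intersection lattice. The \emph{Milnor fibre}
$F=\{Q=1\}$ carries the monodromy $z\mapsto e^{2\pi i/n}z$, whose action
on $\HH_1(F;\ZZ)$ we denote by $h$. Let $e_d$ be the multiplicity of a
primitive $d$th root of unity as an eigenvalue on $\HH_1(F;\CC)$.
Papadima and Suciu \cite{PS1,PS2} proved that
\begin{equation}\label{eq:modular}
 e_{p^j}\le\beta_p(\cA)\qquad(p\text{ prime},\ j\ge1).
\end{equation}

Suppose from now on that $\cA$ has rank at least three. The braid
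arrangement of rank three has $\beta_3\ne0$, and the Hesse arrangement has
$\beta_2\ne0$. For $p\ge5$ the number $\beta_p$ vanishes on graphic
arrangements \cite{MP} and on reflection arrangements \cite{MPP}, and
Papadima and Suciu conjecture that $e_{p^j}=0$ for all such primes
\cite{PS2}. This raises the problem of deciding for which primes
$\beta_p$ can be nonzero. The answer cannot be purely combinatorial,
because for every odd $p$ the matroid of the affine plane over $\FF_p$ has
$\beta_p\ge2$.

Nor does the answer follow formally from information about $\HH_1(F;\CC)$.
Yoshinaga \cite{Yo} found an arrangement of sixteen planes with
$\beta_2\ne0$ and $e_2=0$; its group $\HH_1(F;\ZZ)$ has torsion. We treat
the modular and integral questions directly, and solve the problem above
for every prime except $5$.

\subsection{The vanishing theorem}
The \emph{multiplicity} of a flat of codimension two is the number of
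hyperplanes containing it.

\begin{theorem}[Vanishing of modular resonance]\label{main:beta}
Let $\cA$ be a complex central arrangement of rank at least three.
\begin{enumerate}[label=\textup{(\alph*)}]
\item One has $\beta_p(\cA)=0$ for every prime $p\ge7$.
\item If no flat of codimension two has multiplicity exactly five, then
$\beta_5(\cA)=0$.
\end{enumerate}
\end{theorem}

The rank hypothesis is necessary, since a pencil of $p$ hyperplanes has
$\beta_p=p-2$. We do not know whether the additional hypothesis in (b) can
be dropped.

\subsection{The integral monodromy}
Write $\Phi_d$ for the $d$th cyclotomic polynomial, and put
\[
 P=\Phi_1\Phi_2\Phi_3\Phi_4\Phi_5
  =(t^4-1)(t^2+t+1)(t^4+t^3+t^2+t+1).
\]

\begin{theorem}[A universal annihilator]\label{main:integral}
There is an integer $N=2^a3^b$ such that, for every complex central
arrangement of rank at least three, the following identities hold on
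$\HH_1(F;\ZZ)$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $(h-1)P(h)=0$;
\item $N\cdot P(h)=0$;
\item $h^{60N}=1$.
\end{enumerate}
\end{theorem}

In particular, over a field $\Bbbk$ of any characteristic, the eigenvalues
of the monodromy on $\HH_1(F;\Bbbk)$ have order at most five. The
monodromy is semisimple unless the characteristic is $2$, $3$ or $5$. The
braid and Hesse arrangements show that none of $\Phi_1,\ldots,\Phi_4$ can
be removed from $P$.

\subsection{Strategy of proof}
A generic section reduces both theorems to arrangements of lines in
$\PP^2$. There are then three steps.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \emph{The weighted inequality} (Section~\ref{sec:weighted}).
A stable system of weights on the lines determines a Hermitian metric.
Comparing a global trace with local traces gives a quadratic inequality.
One consequence is that the squares of the multiplicities $\ge6$ add up to
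less than $n^2$.
\item \emph{Cocycles as colourings} (Section~\ref{sec:colour}).
If $\beta_p\ne0$, the lines can be coloured by $\FF_p$ so that different
colours meet only at points whose multiplicity is divisible by $p$. For
$p\ge7$, step (1) forces one colour to occupy more than half of the lines.
We give that colour three fifths of the total weight. Together with a
count of pairs of opposite colours, the weighted inequality then gives a
contradiction.
\item \emph{Finite covers} (Section~\ref{sec:cover}).
A failure of Theorem~\ref{main:integral}(a) produces a finite cover in
which the preimage of every connected component of the blown-up
arrangement is disconnected. The Hodge index theorem makes this
incompatible with step (1). Once (a) is known, each cyclic quotient of the
image of $P(h)$ yields a colouring, and this bounds the exponent of the
image.
\end{enumerate}

\subsection{Related work and organization}
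The interpretation of $\beta_p$ by linear equations at the flats, and its
relation with nets, are developed in \cite{PS2}. For resonance in positive
characteristic see \cite{Fa}. Bailet and Yoshinaga \cite{BY} obtain
vanishing when some line carries at most one point of multiplicity
divisible by $p$. Theorem~\ref{main:beta}(a) needs no condition of this
kind, and it contains the case $p\ge7$ of the vanishing results of
\cite{MP,MPP}.

Proposition~\ref{prop:weighted} is not new. It belongs to the circle of
inequalities of Hirzebruch \cite{Hi} and Langer \cite{La}, and is a form of
the parabolic Bogomolov--Gieseker inequality used by Panov \cite{Pa}. The
proof by balanced metrics that we include is the one of de Borbon and
Panov \cite{BP}; such metrics also appear in work of Barthe \cite{Ba} and
Forster \cite{Fo}. Proposition~\ref{prop:hodge} adapts the use of the
Hodge index theorem on covers found in Nori's paper \cite{No}. The
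constant $N$ comes from the complex Szemer\'edi--Trotter theorem
\cite{To,Za}, which is not needed for Theorem~\ref{main:beta} or
Theorem~\ref{main:integral}(a). Our contribution is the treatment of
cocycles with a dominant colour and the passage to integral homology.

Section~\ref{sec:weighted} proves the inequalities.
Theorem~\ref{main:beta} is proved in Section~\ref{sec:colour} and
Theorem~\ref{main:integral} in Section~\ref{sec:cover}.
Section~\ref{sec:scope} describes what remains open.

\section{The weighted inequality}\label{sec:weighted}

\subsection{Reduction to lines}\label{sub:reduction}
Intersect $\cA$ with a generic linear subspace of dimension three. This
preserves the flats of codimension two and their incidences with the
hyperplanes, and hence the numbers $\beta_p$. By the Lefschetz theorem of
Hamm and L\^e \cite{HL}, it also preserves $\pi_1(M)$ and the homomorphism
$\pi_1(M)\to\ZZ$ induced by $Q$. These determine $\HH_1(F;\ZZ)$ and $h$, as
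we recall in Section~\ref{sub:groups}.

We therefore regard $\cA$, for the rest of the proofs, as a set of $n$
lines in $\PP^2(\CC)$ that do not all pass through one point. For
$x\in\PP^2$ let $\mu_x$ be the number of lines through $x$. We call $x$ a
\emph{multiple point} if $\mu_x\ge2$.

\subsection{Balanced metrics}
Give each line $\ell\in\cA$ a real weight $w_\ell>0$, and put
\[
 W=\sum_\ell w_\ell,\qquad w(x)=\sum_{\ell\ni x}w_\ell.
\]
The weights are \emph{stable} if $w_\ell<W/3$ for every line and
$w(x)<2W/3$ for every point. Choose an equation $f_\ell$ of $\ell$ in the
three-dimensional space $V$ of linear forms.

\begin{lemma}[{A balanced metric; cf.\ \cite{Ba,Fo}}]\label{lem:metric}
For stable weights there is a Hermitian inner product on $V$ such that the
orthogonal projections $\Pi_\ell$ onto the subspaces $\CC f_\ell$ satisfy
$\sum_\ell w_\ell\Pi_\ell=(W/3)\,\mathrm{Id}$.
\end{lemma}
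\begin{proof}
Identify $V$ with $\CC^3$ and consider
$\Psi(g)=\sum_\ell w_\ell\log\|gf_\ell\|$ on $\mathrm{SL}_3(\CC)$. We claim
that $\Psi(g)\to\infty$ when $g$ leaves every compact set. Along such a
sequence write
$g=u'\operatorname{diag}(e^{s_1},e^{s_2},e^{s_3})u$, with $u,u'$ unitary,
$s_1\ge s_2\ge s_3$ and $\sum s_i=0$. After passing to a subsequence, $u$
converges to some $u_\infty$. Let $i(\ell)$ be the index of the first
nonzero coordinate of $u_\infty f_\ell$, and let $W_j$ be the total weight
of the lines with $i(\ell)\ge j$. The lines with $i(\ell)\ge2$ are
concurrent, and at most one has $i(\ell)=3$. Thus $W_2<2W/3$ and
$W_3<W/3$. Up to an additive constant, $\Psi(g)$ is at least
\[
 \sum_\ell w_\ell s_{i(\ell)}
 =\Bigl(\frac{2W}3-W_2\Bigr)(s_1-s_2)
  +\Bigl(\frac W3-W_3\Bigr)(s_2-s_3),
\]
which tends to infinity. This proves the claim.

Hence $\Psi$ attains its minimum at some $g_0$. Use the norm
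$f\mapsto\|g_0f\|$. Differentiating in the direction of a traceless
Hermitian operator $B$ gives $\sum w_\ell\tr(B\Pi_\ell)=0$. So
$\sum w_\ell\Pi_\ell$ is scalar, and its trace is $W$.
\end{proof}

\begin{proposition}[{The weighted inequality; \cite{La,Pa,BP}}]
\label{prop:weighted}
For stable weights and any set $\cP$ of multiple points,
\[
 \sum_{x\in\cP}\Bigl(w(x)^2-2\sum_{\ell\ni x}w_\ell^2\Bigr)
 \le\frac23W^2-2\sum_\ell w_\ell^2.
\]
\end{proposition}
\begin{proof}
Use the metric of Lemma~\ref{lem:metric}. For a multiple point $x$, put
\[
 T_x=\sum_{\substack{\ell,\ell'\ni x\\ \ell\ne\ell'}}
      w_\ell w_{\ell'}\tr(\Pi_\ell\Pi_{\ell'})\ge0,
\]
the sum being over ordered pairs. Two distinct lines meet exactly once, so
taking the trace of the square in Lemma~\ref{lem:metric} gives
$W^2/3=\sum_\ell w_\ell^2+\sum_xT_x$. The Hermitian operator
$S_x=\sum_{\ell\ni x}w_\ell\Pi_\ell$ has rank two and trace $w(x)$.
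Therefore
\[
 T_x=\tr(S_x^2)-\sum_{\ell\ni x}w_\ell^2
 \ge\frac12w(x)^2-\sum_{\ell\ni x}w_\ell^2.
\]
Use this bound for $x\in\cP$, and $T_x\ge0$ at the other points.
\end{proof}

\begin{corollary}[Points of multiplicity at least six]\label{cor:six}
One has $\sum_{\mu_x\ge6}\mu_x^2<n^2$.
\end{corollary}
\begin{proof}
Let $x_0$ be a point of maximal multiplicity $m$. If $m<2n/3$, then $n>3$
and the weights $w_\ell=1$ are stable. Since
$\mu^2\le\frac32\mu(\mu-2)$ for $\mu\ge6$,
Proposition~\ref{prop:weighted} bounds the sum by $n^2-3n$.

Suppose that $m\ge2n/3$, and let $k=n-m\ge1$ be the number of lines missing
$x_0$. A point $x\ne x_0$ with $\mu_x\ge6$ lies on $k_x\ge\mu_x-1\ge5$ of
these lines, so $\mu_x^2\le(k_x+1)^2\le\frac95k_x(k_x-1)$. Counting pairs
gives $\sum k_x(k_x-1)\le k^2$. The sum is therefore at most
$m^2+\frac95k^2<(m+k)^2$.
\end{proof}

\section{Cocycles and colourings}\label{sec:colour}

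This section proves Theorem~\ref{main:beta}, and a weaker statement for the
primes $2$ and $3$ that is used in Section~\ref{sec:cover}.

\subsection{The cocycle equations}
A function $v\colon\cA\to\FF_p$ is a \emph{cocycle} if
\begin{equation}\label{eq:cocycle}
 \mu_x\,v(\ell)=\sum_{\ell'\ni x}v(\ell')
 \qquad\text{for every multiple point $x$ and every $\ell\ni x$.}
\end{equation}
This is the condition $\sigma\cdot\sum v(\ell)e_\ell=0$. Indeed, the
degree-two part of the Orlik--Solomon algebra is the direct sum of its
local parts, and the standard derivation $\partial$, with
$\partial e_\ell=1$, is injective on each of them \cite{OT}. Applying
$\partial$ to the local product gives \eqref{eq:cocycle}; see also
\cite{PS2}. The coboundaries are the constant functions. Thus
$\beta_p(\cA)\ne0$ if and only if there is a nonconstant cocycle.

Fix a nonconstant cocycle $v$, and call $v(\ell)$ the \emph{colour} of
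$\ell$. We may add a constant to $v$, and so make any chosen colour equal
to $0$. A point is \emph{polychrome} if it lies on lines of two different
colours. Let $\cP$ be the set of polychrome points; all sums over $x$ in
this section run over $\cP$. Let $n_c$ be the number of lines of colour
$c$, and $\mu_{x,c}$ the number of those through $x$. Put
\[
 n'=n-n_0,\qquad r_x=\mu_{x,0},\qquad s_x=\mu_x-r_x.
\]

\begin{lemma}[Polychrome points]\label{lem:basic}
The following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $x\in\cP$ one has $p\mid\mu_x$,
$\sum_{\ell\ni x}v(\ell)=0$ and $s_x\ge2$.
\item For $c\ne c'$ one has $\sum_x\mu_{x,c}\mu_{x,c'}=n_cn_{c'}$. In
particular $\sum_xr_xs_x=n_0n'$.
\item If every polychrome point has multiplicity at least $K$, then
$(K-1)r_x<n$ for every $x\in\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
Subtract the equations \eqref{eq:cocycle} for two lines of different
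colours through $x$. This gives $p\mid\mu_x$, and hence the colours at $x$
add up to zero. At least one of them is nonzero, so at least two are. This
proves (a). Part (b) holds because two lines of different colours meet at
exactly one point, which is polychrome.

For (c), we first find a line of nonzero colour missing $x$. Some line
misses $x$. If every line of nonzero colour passed through $x$, that line
would have colour $0$, and would meet a line of nonzero colour at a point
$y\in\cP$ with $s_y=1$, contrary to (a). So let $\ell$ have nonzero colour
and miss $x$. It meets the $r_x$ lines of colour $0$ through $x$ in $r_x$
distinct polychrome points. Each of them lies on at least $K-1$ lines other
than $\ell$, and these sets of lines are disjoint.
\end{proof}

\begin{lemma}[A dominant colour]\label{lem:dominant}
If every polychrome point has multiplicity at least six, then one colour is
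taken by more than $n/2$ lines.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:basic}(b) and Corollary~\ref{cor:six},
\[
 \sum_c\Bigl(n_c^2-\sum_x\mu_{x,c}^2\Bigr)=n^2-\sum_x\mu_x^2>0.
\]
Some summand on the left is positive, and we may assume that it belongs to
$c=0$. Then $n_0,n'>0$, and $\sum r_x^2=\alpha n_0^2$ with $0<\alpha<1$.
The Cauchy--Schwarz inequality and $\sum r_xs_x=n_0n'$ give
$\sum s_x^2\ge n'^2/\alpha$. Hence
\[
 (n_0+n')^2>\sum_x(r_x+s_x)^2\ge\alpha n_0^2+2n_0n'+n'^2/\alpha.
\]
Rearranging and dividing by $1-\alpha$, we obtain
$n_0^2>n'^2/\alpha>n'^2$.
\end{proof}

\subsection{Opposite colours}
The weighted inequality is weakest at points with $s_x=2$. At such a point
the two nonzero colours are opposite, and for odd $p$ at most about half of
all pairs of lines of nonzero colour are of this kind. The following lemma
records this restriction. Put
\[
 q_x=\sum_{\substack{c,c'\ne0\\ c\ne c'}}\mu_{x,c}\mu_{x,c'}
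     +\sum_{c\ne0}\mu_{x,c}\mu_{x,-c}\ge0,
\]
where the first sum is over ordered pairs.

\begin{lemma}[Counting opposite pairs]\label{lem:opposite}
Let $p\ge5$. Then $\sum_xq_x\le n'^2$, and $q_x\ge4$ at every $x\in\cP$
with $s_x\le4$.
\end{lemma}
\begin{proof}
Since $c\ne-c$ for $c\ne0$, Lemma~\ref{lem:basic}(b) applies to every term
of $q_x$. It gives
\[
 \sum_xq_x=n'^2-\sum_{c\ne0}n_c^2+\sum_{c\ne0}n_cn_{-c}
 =n'^2-\frac12\sum_{c\ne0}(n_c-n_{-c})^2\le n'^2.
\]
If $s_x=2$, the two nonzero colours at $x$ are opposite, and each of the
two sums defining $q_x$ equals $2$. If $s_x$ is $3$ or $4$, the nonzero
colours at $x$ cannot all be equal, because they add up to zero and
$p\nmid s_x$. The first sum is then at least $2(s_x-1)\ge4$.
\end{proof}

\begin{lemma}[The local estimate]\label{lem:local}
Let $\rho>1$ be real, and let $r\ge0$ and $s\ge2$ be integers with
$r+s\ge7$. Let $q\ge0$, with $q\ge4$ if $s\le4$. Put
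\[
 u=\frac r\rho,\qquad E=\frac{9r(r-2)}{4\rho^2}+s(s-2).
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\rho\le14/5$, then $E\ge\frac76us$.
\item If $\rho\ge14/5$, then $E+\frac23q\ge\frac{11}6us$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $r>0$ we have
\begin{equation}\label{eq:E}
 E=\frac94u^2\Bigl(1-\frac2r\Bigr)+s^2\Bigl(1-\frac2s\Bigr).
\end{equation}

(a) If $r\le2$, then $s\ge5$ and $u\le2$, so
$E\ge s(s-2)-\frac94\ge\frac73s\ge\frac76us$. If $r,s\ge3$, then one of
them is at least $4$, so $(1-2/r)(1-2/s)\ge1/6$. The inequality of
arithmetic and geometric means in \eqref{eq:E} gives
$E\ge3us/\sqrt6\ge\frac76us$. If $s=2$, then $r\ge5$ and
\[
 E=\frac{9(r-2)}{4\rho}u\ge\frac{135}{56}u\ge\frac73u.
\]

(b) If $s=2$, then $r\ge5$, and \eqref{eq:E} gives
\[
 E+\frac23q\ge\frac{27}{20}u^2+\frac83
 \ge\sqrt{72/5}\;u\ge\frac{11}3u.
\]
For $s\ge3$ put $b=s(s-2)+\frac23q$. Since $9/(2\rho)\le45/28$,
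\[
 E+\frac23q=\frac94u^2+b-\frac9{2\rho}u
 \ge\Bigl(3\sqrt b-\frac{45}{28}\Bigr)u.
\]
It suffices to check that $3\sqrt b\ge\frac{11}6s+\frac{45}{28}$. For $s=3$
we have $3\sqrt b\ge\sqrt{51}>199/28$, as required. For $s=4$ we have
$3\sqrt b\ge\sqrt{96}>9>\frac{22}3+\frac{45}{28}$. For $s\ge5$ we have
$b\ge\frac35s^2$, so
$3\sqrt b>\frac{23}{10}s\ge\frac{11}6s+\frac73$.
\end{proof}

\subsection{The primes at least five}

\begin{theorem}[Quintuple points are necessary]\label{thm:colour}
Let $p\ge5$, and let $v\colon\cA\to\FF_p$ be a nonconstant cocycle. Then
$p=5$, and some polychrome point has multiplicity exactly five.
\end{theorem}
\begin{proof}
Otherwise every polychrome point has multiplicity at least seven, by
Lemma~\ref{lem:basic}(a). By Lemma~\ref{lem:dominant} we may assume that
$\rho=n_0/n'>1$. Lemma~\ref{lem:basic}(a) also gives $n'\ge2$.

\emph{Step 1: the weights.}
Give weight $3/(2\rho)$ to each line of colour $0$, and weight $1$ to every
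other line. The two groups have total weights $3n'/2$ and $n'$, so
$W=5n'/2$. Each line has weight less than $3/2$, and $3/2<W/3$. A point
outside $\cP$ has weight at most $3n'/2$. For $x\in\cP$,
Lemma~\ref{lem:basic}(c) gives $6r_x<n<2n_0$, and hence
\[
 w(x)=\frac{3n'}2\cdot\frac{r_x}{n_0}+s_x<\frac{n'}2+n'.
\]
As $3n'/2<2W/3$, the weights are stable.

\emph{Step 2: the upper bound.}
Let $u_x$ and $E_x$ be the quantities of Lemma~\ref{lem:local} for
$(r,s)=(r_x,s_x)$. The term of $x$ in Proposition~\ref{prop:weighted} is
$E_x+3u_xs_x$. By Lemma~\ref{lem:basic}(b), $\sum_xu_xs_x=n'^2$. The
proposition therefore gives
\begin{equation}\label{eq:upper}
 \sum_xE_x<\frac23\Bigl(\frac{5n'}2\Bigr)^2-3n'^2=\frac76n'^2.
\end{equation}

\emph{Step 3: the lower bound.}
If $\rho\le14/5$, summing Lemma~\ref{lem:local}(a) over $\cP$ gives
$\sum E_x\ge\frac76n'^2$. If $\rho\ge14/5$, Lemmas~\ref{lem:local}(b)
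and~\ref{lem:opposite} give
\[
 \sum_xE_x\ge\frac{11}6n'^2-\frac23\sum_xq_x\ge\frac76n'^2.
\]
Both conclusions contradict \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:beta}]
After the reduction of Section~\ref{sub:reduction}, the flats of
codimension two are the multiple points. Under either hypothesis,
Theorem~\ref{thm:colour} shows that every cocycle is constant.
\end{proof}

\subsection{The primes two and three}
We use the following form of the complex Szemer\'edi--Trotter theorem
\cite{To,Za}. There is a constant $C$ such that, for $k\ge2$, any $m$ lines
in $\PP^2(\CC)$ have at most $C(m^2/k^3+m/k)$ points of multiplicity at
least $k$. Let $\varepsilon>0$. Summing over the intervals
$[2^jk,2^{j+1}k)$ shows that the squares of the multiplicities lying in
$[k,\varepsilon m]$ add up to at most
\begin{equation}\label{eq:st}
 8C\,(1/k+\varepsilon)\,m^2.
\end{equation}

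\begin{proposition}[A uniform bound]\label{prop:small}
There is an absolute constant $K$ such that every nonconstant cocycle with
values in $\FF_2$ or $\FF_3$ has a polychrome point of multiplicity less
than $K$.
\end{proposition}
\begin{proof}
Suppose that every polychrome point has multiplicity at least $K\ge4$. Make
$0$ a most frequent colour, so that $n\le3n_0$. Since $s_x\ge2$, counting
pairs of lines gives $|\cP|\le n'^2/2\le2n_0^2$ and
\begin{equation}\label{eq:squares}
 \sum_xs_x^2\le2n'^2,\qquad
 \sum_xr_x^2\le2\sum_xr_x(r_x-1)+|\cP|\le4n_0^2.
\end{equation}
Give $x\in\cP$ the mass $r_xs_x/(n_0n')$. By Lemma~\ref{lem:basic}, the
total mass is one, and each point has mass at most $3/(K-1)$.

Fix $\varepsilon>0$. By \eqref{eq:squares}, at most $6/\varepsilon^2$
points satisfy $r_x>\varepsilon n_0$ or $s_x>\varepsilon n'$. Every other
point has $r_x\in[K/2,\varepsilon n_0]$ or $s_x\in[K/2,\varepsilon n']$.
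Apply \eqref{eq:st} to the lines of colour $0$ in the first case and to the
remaining lines in the second. The Cauchy--Schwarz inequality and
\eqref{eq:squares} bound the mass in either case by
$\sqrt{32C(2/K+\varepsilon)}$. Hence
\[
 1\le2\sqrt{32C(2/K+\varepsilon)}+\frac{18}{\varepsilon^2(K-1)}.
\]
This is false if $\varepsilon$ is chosen small and then $K$ large, both
depending only on $C$.
\end{proof}

\section{From finite covers to integral monodromy}\label{sec:cover}

This section proves Theorem~\ref{main:integral}.
Section~\ref{sub:groups} describes the monodromy in terms of fundamental
groups, Section~\ref{sub:hodge} gives a lower bound opposite to
Corollary~\ref{cor:six}, and Section~\ref{sub:proof} combines the results.

\subsection{The fundamental groups}\label{sub:groups}
Put $\pi=\pi_1(M)$, and let $\epsilon\colon\pi\to\ZZ$ be induced by the
fibration $Q\colon M\to\CC^*$. It sends each meridian to $1$. Thus $F$ is
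connected, $\pi_1(F)=\ker\epsilon$, and $H:=\HH_1(F;\ZZ)$ is the
abelianization of this kernel. It is a finitely generated abelian group.
Conjugation by $g\in\pi$ acts on $H$ as $t^{\epsilon(g)}$, where $t$ is $h$
or $h^{-1}$ according to conventions. The distinction is immaterial,
because $P$ is reciprocal up to sign.

Let $U=M/\CC^*$ be the complement of the lines in $\PP^2$. Then
$\pi_1(U)=\pi/\langle z\rangle$, where $z$ is the central element given by
a $\CC^*$-orbit. It satisfies $\epsilon(z)=n$.

Let $B$ be a small ball in $\PP^2$ about a multiple point $x$. The group
$\pi_1(B\cap U)$ is generated by meridians $g_1,\ldots,g_{\mu_x}$ of the
lines through $x$, whose product $z_x$ is central in that group. We call
them \emph{local meridians}. Lifting $B$ to an affine plane in $\CC^3$ and
choosing a path to the base point, we also regard them as elements of
$\pi$. The element $z_x$ commutes with $g_ig_j^{-1}$, and $g_i$ commutes
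with $z_xg_i^{-\mu_x}$. The classes of these elements in $H$ therefore
satisfy
\[
 (t^{\mu_x}-1)[g_ig_j^{-1}]=0,\qquad (t-1)[z_xg_i^{-\mu_x}]=0.
\]
Since $t^\mu-1$ divides $P$ for $1\le\mu\le5$, we obtain
\begin{align}
 P(t)[g_ig_j^{-1}]&=0&&\text{if $\mu_x\le5$},\label{eq:small}\\
 P(t)[z_xg_i^{-\mu_x}]&=0&&\text{for every $x$}.\label{eq:all}
\end{align}

\subsection{The Hodge index bound}\label{sub:hodge}

\begin{proposition}[{Noncentral meridians; cf.\ \cite{No}}]
\label{prop:hodge}
Let $\varphi\colon\pi_1(U)\to G$ be a surjection onto a finite group under
which no meridian has central image. Let $\cP$ be a set of multiple points.
Suppose that, at each multiple point outside $\cP$, all local meridians
have the same image. Then $\sum_{x\in\cP}\mu_x^2\ge n^2$.
\end{proposition}
\begin{proof}
Let $X$ be the blow-up of $\PP^2$ at $\cP$, with exceptional divisor $E$,
and let $D$ be the strict transform of the arrangement. Then
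$D^2=n^2-\sum_{x\in\cP}\mu_x^2$, so we must show that $D^2\le0$. Let
$f\colon Y\to X$ be the normalization of $X$ in the cover of $U$ defined by
$\varphi$. The surface $Y$ is irreducible, normal and projective, and $f$
is finite and Galois with group $G$.

For an irreducible component $C$ of $f^{-1}(D)$, let $\gamma(C)\in G$ be
the generator of its inertia group given by a small positive loop around
$f(C)$. It is the image of a meridian, and
$\gamma(gC)=g\gamma(C)g^{-1}$ for $g\in G$.

We claim that $\gamma(C)=\gamma(C')$ whenever $C$ and $C'$ have a common
point $y$. Let $B$ be a small ball about $f(y)$, and put
$B^\circ=B\setminus(D\cup E)$. Since $Y$ is normal, the component of
$f^{-1}(B)$ containing $y$ restricts to a connected cover of $B^\circ$. Its
group is the image $G_y$ of $\pi_1(B^\circ)$. Both $\gamma(C)$ and
$\gamma(C')$ are images in $G_y$ of meridians of branches of $D$ in
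$B^\circ$. If $D$ is smooth at $f(y)$, then $D\cup E$ has normal crossings
there, $\pi_1(B^\circ)$ is abelian, and there is only one such meridian.
Otherwise $f(y)$ is a multiple point outside $\cP$. Then $G_y$ is cyclic,
generated by the common image of the local meridians, and every meridian in
$B^\circ$ is conjugate to one of them. The claim follows in both cases.

Thus $\gamma$ has a constant value $\gamma(Z)$ on each connected component
$Z$ of $f^{-1}(D)$. Write $f^*D=\sum_Z\Delta_Z$, where $\Delta_Z$ is a
Cartier divisor supported on $Z$. Since $\gamma(Z)$ is not central, there
is $g\in G$ with $gZ\ne Z$. Then $\Delta_Z\cdot\Delta_{gZ}=0$ and
$\Delta_Z^2=\Delta_{gZ}^2$. By the Hodge index theorem on a resolution of
$Y$, two orthogonal classes cannot both have positive square. Hence
$\Delta_Z^2\le0$ for every $Z$, and
$|G|\,D^2=\sum_Z\Delta_Z^2\le0$.
\end{proof}

\subsection{Proof of the integral theorem}\label{sub:proof}

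\begin{proof}[Proof of Theorem~\ref{main:integral}]
Put $H'=P(t)H$.

(a) Suppose that $(t-1)H'\ne0$. As $H'$ is finitely generated, there is an
integer $m\ge1$ such that $t$ acts nontrivially on the finite group
$A=H'/mH'$. Let $L$ be the kernel of the surjection
\[
 \pi_1(F)\longrightarrow H\xrightarrow{\ P(t)\ }H'\longrightarrow A.
\]
It is normal in $\pi$. Since $\langle z\rangle\cap\pi_1(F)=1$, the quotient
$G=\pi/\langle z\rangle L$ of $\pi_1(U)$ is an extension of $\ZZ/n$ by $A$.
Each meridian acts on $A$ as $t$, so its image in $G$ is not central. By
\eqref{eq:small}, the local meridians at a point of multiplicity at most
five have the same image in $G$. Proposition~\ref{prop:hodge} now gives
$\sum_{\mu_x\ge6}\mu_x^2\ge n^2$, contrary to Corollary~\ref{cor:six}.

(b) Let $\lambda\colon H'\to\ZZ/p^j$ be a surjection, with $p$ prime and
$j\ge1$. We show that $p\le3$ and $p^j<K$, where $K$ is the constant of
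Proposition~\ref{prop:small}.

By (a), the surjection $\psi\colon\pi_1(F)\to\ZZ/p^j$ given by
$\psi(g)=\lambda(P(t)[g])$ is invariant under conjugation by $\pi$. Fix a
meridian $g_0$. Since $\pi=\pi_1(F)\rtimes\langle g_0\rangle$, we may
extend $\psi$ to a homomorphism on $\pi$ by setting $\psi(g_0)=0$. Let
$v(\ell)\in\ZZ/p^j$ be its value on a meridian of $\ell$. By
\eqref{eq:all}, the function $v$ satisfies \eqref{eq:cocycle} in $\ZZ/p^j$.
Its reduction $\bar v$ modulo $p$ is therefore a cocycle. It takes the
value $0$, and it is not identically zero because meridians generate $\pi$
and $\psi$ is surjective. So $\bar v$ is nonconstant.

By \eqref{eq:small}, $\bar v$ has no polychrome point of multiplicity at
most five. Theorem~\ref{thm:colour} gives $p\le3$.
Proposition~\ref{prop:small} then gives a polychrome point $x$ with
$\mu_x<K$. For two suitable lines through $x$, the difference
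$v(\ell)-v(\ell')$ is a unit of $\ZZ/p^j$, and \eqref{eq:cocycle} shows
that $\mu_x$ annihilates it. Hence $p^j\mid\mu_x$ and $p^j<K$.

It follows that $H'$ is finite. Its exponent divides the product $N$ of the
largest power of $2$ and the largest power of $3$ that are less than $K$.

(c) The polynomial $P$ divides $t^{60}-1$. So $h^{60}=1+\eta$, where $\eta$
is a multiple of $P(h)$. By (a) we have $\eta^2=0$, and by (b) we have
$N\eta=0$. Therefore $h^{60N}=1+N\eta=1$.
\end{proof}

\section{Scope and open questions}\label{sec:scope}

\subsection{The ground field}
Complex realizability enters the proof of Theorem~\ref{main:beta} only
through Proposition~\ref{prop:weighted}. Some such input is necessary. For
odd $p$, consider the $p^2$ lines in $\PP^2(\FF_p)$ dual to the points of
an affine plane. Every multiple point has multiplicity $p$. An affine
function sums to zero along each affine line, so every nonconstant affine
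function is a nonconstant cocycle.

\subsection{The prime five}
The argument stops at a definite place. For an arrangement with $t_5$
quintuple points, Proposition~\ref{prop:weighted} with unit weights, when
they are stable, gives $t_5\le2n^2/45-2n/15$. If all polychrome points are
quintuple, the proof of Lemma~\ref{lem:dominant} would need fewer than
$n^2/25$ of them. The first bound does not imply the second once $n\ge30$.

\subsection{Remaining questions}
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item \emph{The last prime.} Is $\beta_5(\cA)=0$ for every complex
arrangement of rank at least three? By \eqref{eq:modular} and
Theorem~\ref{main:integral}, a positive answer would leave only the orders
$1,2,3,4$ for the eigenvalues on $\HH_1(F;\CC)$.
\item \emph{The constant $N$.} Can one take $N=1$? The proof shows that it
would suffice to exclude nonconstant cocycles modulo $2$ and $3$ all of
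whose polychrome points have multiplicity at least six.
\item \emph{Torsion primes.} Theorem~\ref{main:integral} controls the
action of $h$ on the torsion of $\HH_1(F;\ZZ)$, but not the order of that
torsion. Are the primes dividing this order bounded independently of $\cA$?
\end{enumerate}

\end{document}
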